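\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\DeclareMathOperator{\interior}{int}

\begin{document}

\title{Branched covers of roll spun Montesinos knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Miyazawa and Kuhrman obtained an infinite family of homotopy 4-spheres as double branched covers of the roll spins of the Montesinos knots $K(2,3,r)$, $\gcd(r,6)=1$. We prove that all of them are diffeomorphic to $S^4$, and remain so when any even number of twists is added. For the pretzel knot $P(-2,3,7)$ the number of twists is arbitrary. It follows that Kuhrman's homotopy $\CP^2$s are standard. These results come from a criterion for both surgeries on a loop in $\Sigma(p,q,r)\times S^1$ to yield $S^4$. The proofs use no computer calculation.
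\end{abstract}

\maketitle

\section{Introduction}

We work in the smooth category. For a surface $S\subset S^4$, let $\Sigma_2(S)$ be the double cover of $S^4$ branched along $S$. Let $\tau^m\rho^n(K)$ be Litherland's $m$-twist $n$-roll spin \cite{litherland} of a classical knot $K$, and let $P_\pm$ be the unknotted projective plane with Euler number $\pm2$. For $r\ge5$ coprime to $6$, let $K_r=K(2,3,r)$ be the Montesinos knot whose double branched cover is the Brieskorn sphere $\Sigma(2,3,r)$. Up to mirror image, $K_5$ is the torus knot $T(3,5)$ and $K_7$ is the pretzel knot $J=P(-2,3,7)$.

\begin{theorem}\label{thm:main}
For every $r\ge 5$ coprime to $6$ and every even integer $m$,
\[\Sigma_2(\tau^m\rho^{\pm1}(K_r))\cong S^4.\]
\end{theorem}

\begin{theorem}\label{thm:pretzel}
For every integer $m$, $\Sigma_2(\tau^m\rho^1(J))\cong S^4$.
\end{theorem}

Miyazawa \cite{miyazawa} showed that $\Sigma_2(\tau^0\rho^1(J))$ is a homotopy 4-sphere, and Kuhrman \cite{kuhrman} extended this to every $K_r$. Hughes, Kim and Miller \cite[Theorem 1.1]{hkm} proved that for all $K,m,n$,
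\begin{align}
\Sigma_2(\tau^m\rho^n(K))&\cong\Sigma_2(\tau^{m+4}\rho^n(K)),\label{eq:four}\\
\Sigma_2(\tau^m\rho^n(K)\#P_\pm)&\cong\Sigma_2(\tau^{m+2}\rho^n(K)\#P_\pm).\label{eq:two}
\end{align}
They combined this with Teragaito's observation that $\tau^{18}\rho^1(J)$ and $\tau^{19}\rho^1(J)$ are unknotted. This gives Theorem \ref{thm:pretzel} for $m\equiv2,3\pmod4$, and they asked whether Miyazawa's sphere, the case $m=0$, is standard. The recent preprint \cite{computer} answers that question with a computer-assisted simplification of a triangulation.

Theorem \ref{thm:main} settles the whole family. For these knots and $n=\pm1$, with $m$ even, it lowers the period in \eqref{eq:four} to two, removes the projective plane from \eqref{eq:two}, and identifies the manifold. To our knowledge, for $r\ge11$ none of these homotopy spheres was known to be standard, even after a connected sum with $\pm\CP^2$. The further new case in Theorem \ref{thm:pretzel} is $m\equiv1\pmod 4$.

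\begin{corollary}\label{cor:involutions}
Let $S$ be a connected sum of any of the 2-knots in Theorems \ref{thm:main} and \ref{thm:pretzel}. Then $\Sigma_2(S)\cong S^4$ and $\Sigma_2(S\#P_\pm)\cong\mp\CP^2$. Miyazawa's real Seiberg--Witten invariant takes every odd positive value on involutions of the standard $S^4$, and also on involutions of the standard $\CP^2$ that are topologically conjugate to complex conjugation.
\end{corollary}

\begin{proof}
Double branched covers respect connected sums, and $\Sigma_2(P_\pm)\cong\mp\CP^2$. Using a computation of Kang, Park and Taniguchi, Kuhrman \cite[Theorem 1.3]{kuhrman} constructed involutions with the stated properties on homotopy 4-spheres and homotopy $\CP^2$s. They are the covering involutions for $\tau^0\rho^1(K_r)$ and $\tau^0\rho^1(K_r)\#P_\pm$, so the underlying manifolds are standard.
\end{proof}

\begin{remark}
Some hypothesis is needed to lower the period in \eqref{eq:four}. For $r\ge7$, the manifolds $\Sigma_2(\tau^0\rho^0(K_r))$ and $\Sigma_2(\tau^2\rho^0(K_r))$ are the two spins of an aspherical 3-manifold. By Plotnick \cite{plotnick}, they are not homotopy equivalent.
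\end{remark}

We deduce both theorems from a statement about surgery on loops. Let $p,q,r\ge2$ be pairwise coprime, in any order. The quotient of $\pi_1\Sigma(p,q,r)$ by the class of a regular fiber is the triangle group
\[\Delta=\langle x,z\mid x^p=z^r=(xz)^q=1\rangle,\]
where $x$, $z$ and $xz$ are simple loops about the cone points of the base orbifold. An element of the free group $\mathbb F=\langle a,b\rangle$ is \emph{primitive} if it belongs to a free basis. We write $t$ for the class of the circle factor in a product with $S^1$.

\begin{theorem}\label{thm:surgery}
Let $w\in\mathbb F$ be primitive, with exponent sums $\alpha$ in $a$ and $\beta$ in $b$. Let $k\in\Z$, and suppose that
\[\gcd(\alpha,p)=\gcd(\beta k,r)=1.\]
If the image of $g\in\pi_1\Sigma(p,q,r)$ in $\Delta$ is conjugate to $w(x,z^k)$, then surgery on $\Sigma(p,q,r)\times S^1$ along a loop representing $gt$ yields $S^4$, for both framings.
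\end{theorem}

The strategy is to add one tube to the belt sphere of the surgery and to recognize the exterior of the resulting torus as that of the unknotted torus. A theorem of Montesinos then handles both framings at once. Naylor and Schwartz \cite{naylorschwartz}, building on an observation of Iwase, used this strategy for Gluck twists. Here we do not know in advance that either surgery gives $S^4$, so we must recognize the exterior abstractly. We describe it in terms of tubed twist spins in two different ways. Each description supplies some self-diffeomorphisms, and together they allow us to run the Euclidean algorithm. The idea that a tube lets one alter the knot being twist spun goes back at least to Satoh \cite{satoh}.

We do not settle the following general question. In particular, we do not treat odd $m$ for the knots $K_r$ with $r\ge 11$.

\begin{question}
Is every simply connected $\Sigma_2(\tau^m\rho^n(K))$ diffeomorphic to $S^4$?
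\end{question}

\subsection*{Organization}
Section \ref{sec:surgery} contains the proof of Theorem \ref{thm:surgery}. In Section \ref{sec:covers} we compute the homotopy class of the branch curve of $K_r$ and deduce Theorems \ref{thm:main} and \ref{thm:pretzel}.

\section{Proof of Theorem \ref{thm:surgery}}\label{sec:surgery}

We write $\nu(\cdot)$ for a tubular neighborhood. To \emph{fill} a 3-torus boundary component along a primitive class $\sigma\in H_1(T^3)$ is to glue in $T^2\times D^2$ so that $\partial D^2$ represents $\sigma$. The result depends only on $\pm\sigma$. Let $E$ be the exterior of the unknotted torus in $S^4$.

\begin{theorem}[Montesinos \cite{montesinos}; see also Larson \cite{larson}]\label{thm:montesinos}
Every multiplicity one torus surgery on the unknotted torus yields $S^4$. Equivalently, every filling of $E$ with trivial first homology is diffeomorphic to $S^4$.
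\end{theorem}

A \emph{tube} on a 2-sphere $S$ in an oriented 4-manifold $X$ is always attached so that the result is a torus. Let $\mu$ be a meridian of $S$. The core arc of the tube determines a double coset $\langle\mu\rangle\eta\langle\mu\rangle$ in $\pi_1(X\setminus S)$, and we say that the tube runs \emph{along $\eta$}. This double coset determines the torus up to isotopy \cite{boyle}. Indeed, homotopic arcs in a 4-manifold are isotopic, and exactly one of the two ways to tube along a given arc is orientable.

Let $\Theta$ be a torus with an open disk removed, and identify $\pi_1\Theta$ with $\mathbb F$ using simple curves $a,b$ that meet once.

\begin{definition}
Let $W$ be a compact connected oriented 4-manifold and let $\xi,\eta\in\pi_1W$. Embed $\Theta\times D^2$ in $\interior W$ so that $a$ and $b$ represent $\xi$ and $\eta$. Set
\[Q(W;\xi,\eta)=\bigl(W\setminus\interior(\Theta\times D^2)\bigr)\cup(D^2\times D^2),\]
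where $\partial D^2\times D^2$ is glued to $\partial\Theta\times D^2$ by a product map.
\end{definition}

The boundary of $Q(W;\xi,\eta)$ is $\partial W\sqcup T^3$. Its fundamental group is obtained from $\pi_1W$ by killing $[\xi,\eta]$, so its first homology is $H_1(W)$.

\begin{lemma}\label{lem:Q}\leavevmode
\begin{enumerate}
\item Up to diffeomorphism rel $\partial W$, the manifold $Q(W;\xi,\eta)$ is independent of the embedding. It is unchanged if $(\xi,\eta)$ is replaced by $(w(\xi,\eta),w'(\xi,\eta))$ for a basis $(w,w')$ of $\mathbb F$.
\item Let $X$ be obtained by surgery on $W$ along $\xi$, with either framing. Then $Q(W;\xi,\eta)$ is the exterior in $X$ of the belt sphere with a tube along $\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Reflecting the $D^2$ factor does not change $Q$, so we may assume that the embedding preserves orientation. The manifold $\Theta\times D^2$ consists of a 0-handle and two 1-handles. By general position, the embedding is determined up to isotopy by $(\xi,\eta)$ and a framing in $\Z/2$ for each 1-handle. Choose $\psi\colon\Theta\to S^1$ equal to $1$ near $\partial\Theta$, with arbitrary degrees on $a$ and $b$. Precomposing with $(u,v)\mapsto(u,\psi(u)v)$ changes the framings by these degrees. It changes neither the image of the embedding nor the gluing map. This proves independence. The second assertion follows because every automorphism of $\mathbb F$ is induced by a diffeomorphism of $\Theta$.

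(2) Choose the embedding to induce the given framing on $a$. Let $D\subset D^2$ be the disk of radius $\frac12$, and let $S^1\times I\subset\interior\Theta$ be a neighborhood of $a$. The surgery replaces $S^1\times I\times D$ with
\[D^2\times\partial(I\times D)=(D^2\times I\times\partial D)\cup(D^2\times\partial I\times D).\]
It therefore turns $\Theta\times D^2$ into $(Y\times S^1)\cup(\Theta'\times D)$. Here $\Theta'$ is the disk obtained by compressing $\Theta$ along $a$, and $Y$ is the solid torus obtained from $\Theta\times[\frac12,1]$ by attaching a 2-handle along $a\times\{\frac12\}$. The piece $\Theta'\times D$ is the handle in the definition of $Q$. Thus $Q$ is the complement of the interior of $Y\times S^1$.

Cut $b$ along $a$ and extend it to an arc $b'\subset\Theta'$ joining the centers of the disks $D^2\times\partial I$. The curve $(\{0\}\times I)\cup b'$ is a longitude of $Y$, so its product with $\partial D$ is isotopic to the core of $Y\times S^1$. This product is the belt sphere $\{0\}\times\partial(I\times D)$, tubed using the 1-handle $b'\times D$.
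\end{proof}

Next we relate this construction to twist spinning. Let $K$ be an oriented knot in a compact oriented 3-manifold $N$, with positive meridian $\mu$. Let $W_p(N,K)$ be the filling of $(N\setminus\interior\nu(K))\times S^1$ along $t\mu^{-p}$. In its fundamental group, $t=\mu^p$ is central.

Choose a ball $B$ meeting $K$ in a diameter, and let $(N^\circ,K^\circ)$ be the result of deleting its interior from $(N,K)$. The $p$-twist spin of $K$ is the pair
\[(X_p(N),S_K)=\bigl((N^\circ,K^\circ)\times S^1\bigr)\cup\bigl((\partial B,\partial K^\circ)\times D^2\bigr),\]
where the gluing rotates $\partial B$ about the diameter $-p$ times as we go around $\partial D^2$. The manifold $X_p(N)$ depends on $K$ only through this oriented diameter.

\begin{lemma}\label{lem:spin}
For any $\eta$, the manifold $Q(W_p(N,K);\mu,\eta)$ is diffeomorphic rel $\partial N\times S^1$ to the exterior in $X_p(N)$ of $S_K$ with a tube along $\eta$.
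\end{lemma}

\begin{proof}
Take $\nu(K)=B\cup\nu(K^\circ)$, so that $\partial\nu(K)$ is a union of meridional annuli $A\subset\partial B$ and $A'$. The filling piece in $W_p(N,K)$ is $(A\cup A')\times D^2$, glued by the same meridional rotation. Removing $A'\times D^2\cong S^1\times B^3$ leaves the exterior of $S_K$. Hence $X_p(N)$ is a surgery on $W_p(N,K)$ along $\mu$, with belt sphere $S_K$. Now apply Lemma \ref{lem:Q}(2).
\end{proof}

The main geometric step is that a tube makes a twist spin forget most of the knot.

\begin{proposition}\label{prop:tube}
Let $L_0,L_1\subset N$ be oriented knots that agree near $B$. Let $H\subset N^\circ$ be a solid torus meeting $\partial N^\circ$ in two disks about the points of $\partial L_0^\circ=\partial L_1^\circ$. Suppose that
\begin{enumerate}
\item for each $i$, $H$ is the union of $\nu(L_i^\circ)$ and a 1-handle with core $c_i$, and
\item the cycle $L_0^\circ-L_1^\circ$ is null-homologous in $H$.
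\end{enumerate}
Let $T_i$ be $S_{L_i}$ with a tube along $c_i\times\{1\}$. Then $T_0$ and $T_1$ are isotopic in $X_p(N)$.
\end{proposition}

\begin{proof}
Let $F$ be the closure of $\partial H\setminus\partial B$, a twice-punctured torus. We first isotope each $T_i$ so that it meets $N^\circ\times S^1$ in the graph of a map $f_i\colon F\to S^1$.

Choose oriented trivializations $\nu(L_i^\circ)=L_i^\circ\times D^2$ that agree near $\partial B$. Push the annulus $L_i^\circ\times S^1$ in the normal direction, sending
\[((u,0),\theta)\longmapsto((u,\theta),\theta)\in(L_i^\circ\times\partial D^2)\times S^1.\]
Extend this normal vector field over the two disks of $S_{L_i}$ in $\partial B\times D^2$, allowing zeros, in the same way for $i=0,1$. After the push, the annulus is the graph of the projection $f_i\colon L_i^\circ\times\partial D^2\to S^1$.

Homotope $f_i$, away from $\partial B$, so that it equals $1$ near the feet of the 1-handle $\nu(c_i)$. This changes its graph by an isotopy. Now $\nu(c_i)\times\{1\}$ is a 1-handle attached to the sphere. Tubing along it replaces the graph by the graph of the extension of $f_i$ by $1$ to $F$. The resulting closed surface is orientable, and the sphere has moved only within a tubular neighborhood of $S_{L_i}$. So this surface is isotopic to $T_i$, and we rename it $T_i$.

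The map $f_i$ extends over $H\setminus L_i^\circ$ with degree one on meridians of $L_i^\circ$. If $D_H$ is a meridian disk of $H$ with boundary in $F$, the degree of $f_i$ on $\partial D_H$ is therefore $D_H\cdot L_i^\circ$. By (2), this number is independent of $i$. Consequently $f_1/f_0$, which equals $1$ near $\partial F$, extends to a map $\varphi\colon H'\to S^1$. Here $H'$ is a slightly larger neighborhood of $H$ in $N^\circ$, and we may take $\varphi=1$ near $\partial B$.

Define a diffeomorphism $G$ of $(H'\times S^1)\cup(\partial B\times D^2)$ by
\[G(u,\theta)=(u,\varphi(u)\theta)\]
on the first piece and by the identity on the second. It takes the graph of $f_0$ to the graph of $f_1$, so $G(T_0)=T_1$. On the other hand, $G$ preserves $S_{L_0}$, and all the isotopies above took place in the domain of $G$. Hence $G(T_0)$ is isotopic to $S_{L_0}$ with a tube along $G(c_0\times\{1\})$. The class of this arc differs from that of $c_0\times\{1\}$ by a power of $t=\mu^p$. The two arcs thus have the same double coset, and $G(T_0)$ is isotopic to $T_0$.
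\end{proof}

We apply this to a neighborhood of two multiple fibers in a torus fibration. Fix coprime $p,r\ge2$. Let $R$ be a pair of pants with $\pi_1R=\langle x,z\rangle$ and boundary loops $x$, $z$, $xz$. Let $e,h$ be the classes of the two factors of $T^2$. For $s$ coprime to $r$, let $V_s$ be obtained from $R\times T^2$ by filling the boundary components over $x$ and $z$ along
\begin{equation}\label{eq:slopes}
x^pe^{-1}\qquad\text{and}\qquad z^rh^{-s},
\end{equation}
respectively. In $\pi_1V_s$, set $\xi=x$ and $\eta=z^ih^j$, where $si+rj=1$. Then
\[e=\xi^p,\qquad z=\eta^s,\qquad h=\eta^r,\qquad H_1(V_s)=\Z\xi\oplus\Z\eta.\]
Let $\xi^*,\eta^*\colon H_1(\partial V_s)\to\Z$ be the two coordinates of the map to $H_1(V_s)$. Finally, put $Q_s=Q(V_s;\xi,\eta)$.

\begin{proposition}\label{prop:fillings}
If a filling of $Q_s$ along the boundary component $\partial V_s$ has first homology $\Z$, then it is diffeomorphic to $E$.
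\end{proposition}

\begin{proof}
Dehn fill the 3-manifold $R\times S^1_h$ along $z^rh^{-s}$ and along $x$. The result $U_s$ is Seifert fibered over a disk with one exceptional fiber. So it is a solid torus, and its core represents $\eta$. The core $L$ of the second filling is a regular fiber. Thus $L$ lies on a concentric torus and, when oriented by $h$, winds $r$ times around $U_s$. Orient $U_s$ so that $x$ is the positive meridian of $L$. Taking $e$ as the circle factor, we have
\[V_s=W_p(U_s,L).\]
In this description $\xi$ is a meridian of $L$, and $\eta$ generates the fundamental group of the solid torus inside the concentric torus. Both are based at a point of that solid torus next to $L$.

\begin{claim}\label{claim:change}
Let $\psi\colon U_s\to U_{s'}$ be an orientation-preserving diffeomorphism respecting the concentric tori and the oriented cores. There is a diffeomorphism $Q_s\to Q_{s'}$ that restricts to $\psi\times\mathrm{id}$ on $\partial V_s=\partial U_s\times S^1_e$.
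\end{claim}

\begin{proof}[Proof of Claim \ref{claim:change}]
Let $L_0=\psi(L)$, and let $L_1$ be the regular fiber in $U_{s'}$. These knots lie on a concentric torus and have the same winding number. Isotope them in that torus to agree along a short oriented arc, and center $B$ on this arc. Let $U'$ be a smaller concentric solid torus missing $B$. Push each $L_i^\circ$ inward, so that it consists of an embedded arc $\gamma_i\subset\partial U'$ and two short segments running to $\partial B$. The segments are the same for both knots. Let $H$ be a regular neighborhood of the union of $U'$ and the segments.

An isotopy of $U'$ shrinks $\gamma_i$ to a short arc in $\partial U'$. It follows that $H$ is the union of $\nu(L_i^\circ)$ and a 1-handle whose core runs once around $U'$, that is, along $\eta$. Since the winding numbers agree, $L_0^\circ-L_1^\circ$ is null-homologous in $H$. By Proposition \ref{prop:tube} and Lemma \ref{lem:spin},
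\[Q(W_p(U_{s'},L_0);\mu,\eta)\cong Q(W_p(U_{s'},L_1);\mu,\eta)=Q_{s'}\]
rel $\partial U_{s'}\times S^1$. The map $\psi\times\mathrm{id}$ identifies $Q_s$ with the left side.
\end{proof}

By Claim \ref{claim:change}, we may assume from now on that $s=1$.

\begin{claim}\label{claim:shears}
Each of the following automorphisms of $H_1(\partial V_1)$ is induced by a self-diffeomorphism of $Q_1$:
\begin{align*}
v&\longmapsto v+\eta^*(v)\,u&&(u\in\ker\eta^*),\\
v&\longmapsto v+\xi^*(v)\,u&&(u\in\ker\xi^*).
\end{align*}
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:shears}]
The map $\eta^*$ is the winding number in $U_1$. Its kernel is generated by $e$ and the meridian of $U_1$, so for the first family it suffices to treat these two values of $u$. For the meridian, apply Claim \ref{claim:change} to a twist of $U_1$ along a meridian disk.

For $u=e$, let $\varphi\colon U_1\to S^1$ have degree one on the core. The map $(y,\theta)\mapsto(y,\varphi(y)\theta)$ of $(U_1\setminus\interior\nu(L))\times S^1$ preserves the filling slope $x^pe^{-1}$, so it extends over $V_1$. It induces the desired map on $H_1(\partial V_1)$ and sends $(\xi,\eta)$ to $(\xi,\eta\xi^p)$. By Lemma \ref{lem:Q}(1), it gives a self-diffeomorphism of $Q_1$.

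Since $s=1$, the slopes \eqref{eq:slopes} are $x^pe^{-1}$ and $z^rh^{-1}$, and $(\xi,\eta)=(x,z)$. The construction is therefore symmetric under exchanging $(x,e,p)$ with $(z,h,r)$. The same argument, with $h$ as the circle factor, gives the second family.
\end{proof}

The map $(\xi^*,\eta^*)$ sends $xz$, $e$, $h$ to $(1,1)$, $(p,0)$, $(0,r)$. It is onto because $\gcd(p,r)=1$. So we may identify $H_1(\partial V_1)$ with $\Z^3$ in such a way that $\xi^*$ and $\eta^*$ are the first two coordinates. Claim \ref{claim:shears} lets us add any multiple of the first coordinate, or of the second, to either of the other two coordinates.

The filling along $\sigma$ has first homology $\Z$ exactly when $\xi^*(\sigma)$ and $\eta^*(\sigma)$ are coprime. In that case the Euclidean algorithm takes $\sigma$ to a vector $(1,0,*)$, and one more move takes it to $(1,0,0)$. Hence all fillings with first homology $\Z$ are diffeomorphic.

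It remains to identify one of them. Take $\sigma=xz$, a longitude of $U_1$. Dehn filling $U_1$ along this curve gives $S^3$. The torus knot $L$ meets the meridian $xz$ of the new solid torus once, so it is unknotted. Its twist spin is the unknotted 2-sphere in $S^4$. The group of this sphere is $\langle\mu\rangle$, so every tube on it gives the unknotted torus. By Lemma \ref{lem:spin}, this filling of $Q_1$ is $E$.
\end{proof}

To prove Theorem \ref{thm:surgery}, we lift $x$ and $z^k$ so that Proposition \ref{prop:fillings} applies.

\begin{proof}[Proof of Theorem \ref{thm:surgery}]
Put $M=\Sigma(p,q,r)$ and $W=M\times S^1$. Let $V\subset W$ be the product of $S^1$ with the exterior of the exceptional fiber of order $q$. Then $V$ is obtained from $R\times T^2$ by filling two boundary components. Since $M$ is a homology sphere, $H_1(V)\cong\Z^2$. The fiber subgroup $Z=\pi_1T^2$ gives a central extension
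\[1\longrightarrow Z\longrightarrow\pi_1V\longrightarrow\Gamma=\langle x,z\mid x^p=z^r=1\rangle\longrightarrow1.\]
The cokernel of $Z\to H_1(V)$ is the cyclic group $C=\Z/p\oplus\Z/r$. In particular, $Z$ embeds in $H_1(V)$ with index $pr$.

Conjugate $g$ so that it maps to $w(x,z^k)\in\Delta$. The group $Z$ surjects onto the kernel of $\pi_1W\to\Delta$. So $w(x,z^k)\in\Gamma$ has a lift $\ell\in\pi_1V$ that maps to $gt\in\pi_1W$. The class $[\ell]\in H_1(V)$ is primitive, since it maps to a generator of $H_1(W)$. Its image $(\alpha,\beta k)$ generates $C$ by hypothesis.

Complete $w$ to a basis $(w,w')$ of $\mathbb F$, and complete $[\ell]$ to a basis $([\ell],c)$ of $H_1(V)$. By adding a multiple of $[\ell]$ to $c$, we arrange that $c$ and $w'(x,z^k)$ have the same image in $C$. Then $w'(x,z^k)\in\Gamma$ has a lift $\ell'\in\pi_1V$ with $[\ell']=c$.

Let $\xi,\eta$ be the images of $a,b$ under the homomorphism $\mathbb F\to\pi_1V$ given by $w\mapsto\ell$ and $w'\mapsto\ell'$. These elements project to $x$ and $z^k$ in $\Gamma$, and they form a basis of $H_1(V)$. The elements
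\[e=\xi^p,\qquad h=\eta^r\]
lie in $Z$ and generate a subgroup of index $pr$ in $H_1(V)$. They are therefore a basis of $Z$.

Choose $s$ with $sk\equiv1\pmod r$. Changing the product structure on $R\times T^2$ by a map $R\to T^2$ multiplies the horizontal loops $x$ and $z$ by arbitrary elements of $Z$. We may thus assume that these loops represent $\xi$ and $\eta^s$ in $\pi_1V$. The primitive classes $x^pe^{-1}$ and $z^rh^{-s}$ on the two filled 3-tori are then trivial in $\pi_1V$. For each of these 3-tori, the kernel of the map to $\pi_1V$ has rank at most one, because $Z$ injects. Hence these classes are the filling slopes. This identifies $(V;\xi,\eta)$ with $(V_s;\xi,\eta)$.

Now $Q(W;\xi,\eta)$ is a filling of $Q_s$ along $\partial V_s$, and its first homology is $H_1(W)\cong\Z$. By Lemma \ref{lem:Q}(1) and Proposition \ref{prop:fillings},
\[Q(W;\ell,\ell')\cong Q(W;\xi,\eta)\cong E.\]
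By Lemma \ref{lem:Q}(2), either surgery on $W$ along $\ell=gt$ is a filling of $E$. It has trivial first homology, so it is $S^4$ by Theorem \ref{thm:montesinos}.
\end{proof}

\section{Branched covers of twist-roll spun Montesinos knots}\label{sec:covers}

We first recall a surgery description of the covers, following Kuhrman \cite[Section 2.3]{kuhrman}.

\begin{lemma}\label{lem:cover}
Let $M$ be the double cover of $S^3$ branched along a knot $K$, and let $g\in\pi_1M$ be the class of the suitably oriented preimage $\widetilde K$ of $K$. For even $m$, the manifold $\Sigma_2(\tau^m\rho^n(K))$ is a surgery on $M\times S^1$ along $g^nt$.
\end{lemma}

\begin{proof}
Litherland's deformation is a diffeomorphism of $(S^3,K)$ supported in a collar of $\partial\nu(K)$, where it twists $m$ times meridionally and $n$ times longitudinally. The pair $(S^4,\tau^m\rho^n(K))$ is obtained from its mapping torus by surgery on the circle swept out by a point of $K$. For even $m$, the deformation lifts to the twist of $M$ by $m/2$ meridians and $n$ longitudes in a collar of $\partial\nu(\widetilde K)$. The branched cover is the corresponding surgery on the mapping torus of this lift. Rotating the solid torus $\nu(\widetilde K)$ gives an isotopy from the lift to the identity, during which a point of $\widetilde K$ travels $n$ times around $\widetilde K$. This identifies the mapping torus with $M\times S^1$ and the surgery circle with $g^nt$.
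\end{proof}

From now on, $\Delta=\langle x,z\mid x^2=z^r=(xz)^3=1\rangle$ and $y=(xz)^{-1}=z^{-1}x$. We will use the relation $(xz)^3=1$ in the form
\begin{equation}\label{eq:braid}
xz^{-1}x=zxz.
\end{equation}

\begin{proposition}\label{prop:word}
Let $u=z^{(r+1)/2}$, so that $u^2=z$. Up to conjugation and inversion, the image of $\widetilde K_r$ in $\Delta$ is $(xu)^3u^3$.
\end{proposition}

\begin{proof}
The covering involution of $M=\Sigma(2,3,r)$ preserves the Seifert fibration and reverses the orientation of the fibers. On the base it induces reflection in a circle through the three cone points \cite[Chapter 12]{bz}. The base is the double of a triangle with angles $\pi/2,\pi/3,\pi/r$; let $d$ be the perimeter of this triangle. Its copies tile $\mathbb H^2$, or $S^2$ if $r=5$, and the cover of $M$ with deck group $\Delta$ is a circle bundle over the tiled surface.

A lift of the involution to this bundle that has a fixed point covers the reflection in a line $\mathcal L$ of the tiling. It fixes two points in each fiber over $\mathcal L$, so its fixed set is a covering space of $\mathcal L$. A lift of the loop $\widetilde K_r$ therefore projects to a path running along such a line without turning back. Since $\widetilde K_r$ meets each regular fiber over the boundary of the triangle twice, the path has length $2d$. So the image of $\widetilde K_r$ in $\Delta$ translates $\mathcal L$ through the distance $2d$. We may choose the lift so that $\mathcal L$ contains any given edge.

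Label the vertices of one triangle $A_3,A_2,A_r$ in counterclockwise order, with angle $\pi/j$ at $A_j$. Take $y,x,z$ to be the counterclockwise rotations about these vertices through $2\pi/3,\pi,2\pi/r$, acting on the left. Writing each as a product of two reflections gives $yxz=1$, as required. Let $\mathcal L$ contain $A_2A_3$.

At $A_3$, the edge toward $A_r$ lies at angle $\pi/3$ counterclockwise from the edge toward $A_2$. So the next edge of $\mathcal L$ is $y(A_3A_r)$. At $A_r$, the edge toward $A_2$ lies at angle $\pi/r$ counterclockwise from the edge toward $A_3$. So the following edge of $\mathcal L$ is $\omega(A_rA_2)$, where
\[\omega=yz^{(r-1)/2}=z^{-1}xu^{-1}.\]
Thus $A_2$ and $\omega A_2$ lie on $\mathcal L$ at distance $d$. The product of the half-turns about these points is the required translation or its inverse. Writing $\sim$ for conjugacy and using \eqref{eq:braid}, we find
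\begin{align*}
x\,\omega x\omega^{-1}&=xz^{-1}x\,u^{-1}xu\,xz\\
&=zxz\,u^{-1}xu\,xz\\
&\sim xu\,xu\,xz^2=(xu)^3u^3.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $k=3(r+1)/2$, which is coprime to $r$, and choose $i$ with $3i\equiv1\pmod r$. Then $z^k=u^3$ and $z^{ki}=u$. The word
\[w=(ab^i)^3b\]
is primitive, since $w$ and $ab^i$ generate $\mathbb F$. Its exponent sums are $\alpha=3$ and $\beta=3i+1\equiv2\pmod r$. So $\gcd(\alpha,2)=\gcd(\beta k,r)=1$, and the same holds for $w^{-1}$. By Proposition \ref{prop:word}, the image of $\widetilde K_r$ in $\Delta$ is conjugate to $w(x,z^k)^{\pm1}$. The theorem follows from Lemma \ref{lem:cover} and Theorem \ref{thm:surgery}.
\end{proof}

\begin{remark}
The description of $\widetilde K_r$ as a translation through $2d$ appears in \cite[Section 4.2]{kuhrman}. The word obtained there is the commutator $xz^kxz^{-k}$ with $k=(r+3)/2$. This differs from ours: for $r=7$ its translation length is about $1.74$, whereas $2d\approx2.90$. The discrepancy seems to come from the order in which rotations are composed, and the conclusion does not depend on it. Indeed, since $x=zy$, the commutator is conjugate to $(yz^{1-k})^2z^{2k}$. For any $k$ coprime to $r$, Theorem \ref{thm:surgery} applies to this element as well, using the pair $(y,z^{2k})$, $p=3$, and a word $(ab^i)^2b$.
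\end{remark}

For the remaining case of Theorem \ref{thm:pretzel}, we use the Poincar\'e sphere.

\begin{lemma}\label{lem:poincare}
If $g\in\pi_1\Sigma(2,3,5)$ is not central, then both surgeries on $\Sigma(2,3,5)\times S^1$ along $gt$ yield $S^4$.
\end{lemma}

\begin{proof}
Here $\Delta$ is the alternating group on five letters. Its four nontrivial conjugacy classes are represented by $x=zy$, $y^{-1}=xz$, $z^{-1}=yx$ and $z^2$. For the first three, apply Theorem \ref{thm:surgery} with $w=ab$, $k=1$, and the appropriate ordering of the cone points. By \eqref{eq:braid}, $xz^2$ is conjugate to $z^{-1}$, so $z^2=(xz^2)^5z^2$. For this class, apply Theorem \ref{thm:surgery} with $w=(ab)^5b$ and $k=2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pretzel}]
Write $X_m=\Sigma_2(\tau^m\rho^1(J))$. Theorem \ref{thm:main} covers even $m$, and $X_{19}\cong S^4$ because $\tau^{19}\rho^1(J)$ is unknotted (see \cite[Section 1]{hkm}). By \eqref{eq:four}, it remains to treat $X_{17}$. This manifold is simply connected by \eqref{eq:two}.

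By Litherland \cite{litherland}, the 2-knot $\tau^{17}\rho^1(J)$ is fibered, and its closed fiber is the 17-fold cyclic cover of $S^3_{17}(J)$. Bleiler and Hodgson \cite{bh} showed that $S^3_{17}(J)$ is a spherical space form whose group is the product of $\Z/17$ and the binary icosahedral group. So the closed fiber is $\Sigma(2,3,5)$.

The fibration lifts to the double branched cover. Hence $X_{17}$ is a surgery on a section of a $\Sigma(2,3,5)$-bundle over $S^1$. Every diffeomorphism of $\Sigma(2,3,5)$ is isotopic to the identity \cite{bo}, so the bundle is a product and the section represents some $gt$. The group $\pi_1X_{17}$ is obtained from $\pi_1\Sigma(2,3,5)$ by making $g$ central. As this quotient is trivial, $g$ is not central. Lemma \ref{lem:poincare} now gives $X_{17}\cong S^4$.
\end{proof}

\end{document}
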